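\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[1]{wide}
\setlist[enumerate]{label=\rm{(\arabic*)}}
\usepackage[colorlinks, linktocpage, citecolor = blue, linkcolor = blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{mainprop}[maintheorem]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\k}{\mathrm{k}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\SAff}{\mathrm{SAff}}
\newcommand{\Tame}{\mathrm{Tame}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
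\newcommand{\lt}{\mathrm{lt}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}

\title[Two conjugacy classes suffice in $\SAut(\A^n)$]{Products of two conjugacy classes and equations in groups of automorphisms of the affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\mathrm{k}$ be an infinite field and let $n\ge 2$. We prove that the product of any two non-trivial conjugacy classes of $\mathrm{SAut}_{\mathrm{k}}(\mathbb{A}^n)$ is dense, whereas a single class never is. This sharp form of topological simplicity holds in every subgroup that contains the tame automorphisms of Jacobian~$1$. More generally, we determine exactly which systems of words with constants have a dense image in these groups.

In characteristic $0$, every closed subgroup that is normalised by the special affine group, and not contained in it, is shown to be topologically simple.
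\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\k$ be a field and let $n\ge 2$. The polynomial automorphisms of $\A^n$ of Jacobian~$1$ form a group $\SAut_\k(\A^n)$, which carries the Zariski topology of an \emph{ind-group} when $\k$ is infinite (definitions are recalled in Section~\ref{Sec:Not}). We write $\E_n(\k)$ for the subgroup of its tame elements.

Shafarevich stated that $\SAut_\k(\A^n)$ has no closed normal subgroup apart from the two obvious ones \cite[Theorem 5]{Sha81}, but his argument rests on a Lie correspondence that fails for ind-groups \cite{FurterKraft}. Blanc proved the statement for $n=2$ over every infinite field \cite[Theorem 1]{Blanc24}. For $n\ge 3$ he showed, using a result of Lewis \cite{Lewis}, that a non-trivial closed normal subgroup contains $\E_n(\k)$, and left open whether it is the whole group. For the Cremona groups, topological simplicity is due to Blanc and Zimmermann \cite{BZ}.

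Topological simplicity means that the products of conjugates of $f^{\pm1}$ are dense, for each $f\ne \id$. It gives no bound on the number of factors. Nor does it say that a given automorphism is a limit of such products, as a closure in an ind-variety may require limits of limits. Our first result shows that two factors and one limit are enough, in every dimension and in every group $G$ with
\begin{equation}\label{Between}\tag{$\ast$}
\E_n(\k)\subseteq G\subseteq \SAut_\k(\A^n).
\end{equation}
We call \emph{$G$-family} an element of the subgroup of $\SAut_{\k[t,\frac1t]}(\A^n)$ generated by $G$ and the elementary automorphisms. Its value at any $t_0\in \k^*$ lies in $G$.

\begin{maintheorem}\label{ThmTwo}
Let $\k$ be a field, let $n\ge 2$ and let $G$ be a group satisfying \eqref{Between}.
\begin{enumerate}
\item\label{Two1} For all $f_1,f_2\in G\setminus\{\id\}$ and $g\in G$, there are $G$-families $h_1,h_2$ such that
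\[(h_1f_1h_1^{-1})(h_2f_2h_2^{-1})\]
belongs to $\SAut_{\k[t]}(\A^n)$ and has value $g$ at $t=0$.
\item\label{Two2} If $\k$ is infinite, the product of any two non-trivial conjugacy classes of $G$ is dense in $G$, and no single conjugacy class is dense. In particular, $G$ is topologically simple.
\end{enumerate}
\end{maintheorem}

The limit cannot be avoided in general, since $\SAut_\k(\A^2)$ is not simple as an abstract group \cite{Danilov}. Note also that in the plane the conjugacy class of a general element is even closed \cite{Blanc16}.

Theorem~\ref{ThmTwo} solves one particular equation in the limit. We can in fact decide this question for all systems of equations. Let $F_r$ be the free group on $y_1,\ldots,y_r$. An element $w$ of the free product $G*F_r$ is a \emph{word with constants}, the constants being the elements of $G$, and it defines a map $G^r\to G$. We say that $w_1,\ldots,w_m\in G*F_r$ are \emph{independent} if, for each $W\in G*F_m$ that is not conjugate to a constant, the element $W(w_1,\ldots,w_m)\in G*F_r$ is not conjugate to a constant. This is a purely combinatorial condition.

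\begin{maintheorem}\label{ThmWords}
Let $\k$ be an infinite field, let $n\ge 2$ and let $G$ be a group satisfying \eqref{Between}. For $w_1,\ldots,w_m\in G*F_r$, the following are equivalent:
\begin{enumerate}
\item\label{W1} The words $w_1,\ldots,w_m$ are independent.
\item\label{W2} For all $g_1,\ldots,g_m\in G$, there are $G$-families $Y_1,\ldots,Y_r$ such that each $w_j(Y_1,\ldots,Y_r)$ belongs to $\SAut_{\k[t]}(\A^n)$ and has value $g_j$ at $t=0$.
\item\label{W3} The map $(w_1,\ldots,w_m)\colon G^r\to G^m$ has a dense image.
\end{enumerate}
The implication $\ref{W1}\Rightarrow\ref{W2}$ also holds over finite fields. A single word is independent if and only if it is not of the form $\lambda c\lambda^{-1}d$, with $\lambda\in G*F_r$ and $c,d\in G$.
\end{maintheorem}

Condition~\ref{W2} also gives density for the weaker topology studied in \cite{Stampfli} and, over a local field, convergence of the coefficients in bounded degree.

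For comparison, non-trivial words without constants are dominant on connected semisimple algebraic groups \cite{Borel}. Gordeev, Kunyavski\u{\i} and Plotkin extended this to words with \emph{general} constants, provided that erasing the constants leaves a non-trivial word \cite{GKP}. Theorem~\ref{ThmWords} needs neither assumption, and allows more equations than unknowns (Example~\ref{ExMany}). The study of systems of words, and of analogues of Borel's theorem in groups such as the Cremona groups, is suggested in \cite[Section 7]{BGK}.

No description of generators of $\SAut_\k(\A^n)$ is used in the proofs. It is replaced by the following fact: every automorphism is close to a tame one on a $t$-adic polydisc placed far enough from the origin.

\begin{mainprop}\label{PropInfinity}
Let $\k$ be a field, let $n\ge 2$ and let $g\in \SAut_\k(\A^n)$. There are integers $a_1,\ldots,a_n\ge 1$ and $u\in \E_n(\k((t)))$ such that
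\[u^{-1}\circ g\circ (x_1+t^{-a_1},\ldots,x_n+t^{-a_n})\]
has coefficients in $\k[[t]]$ and is the identity modulo $t$.
\end{mainprop}

This is proven in Section~\ref{Sec:Infinity}. The idea of using translations with a pole in $t$ comes from \cite[Proposition 4.2]{Blanc24}. We combine it with a variant of the Perron transformations of local uniformisation \cite{Zariski}, and with an approximation order by order in the spirit of \cite{Anick}. In Section~\ref{Sec:Gluing}, we deduce that arbitrary automorphisms, given on separated polydiscs, can be glued. The cut-off shears used there are borrowed from the theory of holomorphic automorphisms \cite{Andersen,FR}, and displacing a region is a classical tool in simplicity proofs \cite{Epstein}. Theorems~\ref{ThmTwo} and~\ref{ThmWords} are obtained in Section~\ref{Sec:Words}, by realising a finite part of an induced action on such polydiscs.

Our last result weakens the assumption of normality. Write $\SAff_n(\k)$ for the group of affine automorphisms of Jacobian $1$.

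\begin{maintheorem}\label{ThmSAff}
Let $\k$ be a field of characteristic $0$ and let $n\ge 2$. Let $H\subseteq\SAut_\k(\A^n)$ be a closed subgroup, normalised by $\SAff_n(\k)$ and not contained in $\SAff_n(\k)$. Then $H$ contains $\E_n(\k)$ and is topologically simple.
\end{maintheorem}

The first conclusion is a variant of a theorem of Edo, who treated the closed subgroups of $\Aut_\k(\A^n)$ that strictly contain the full affine group \cite[Theorem 1.2]{Edo}. Both conclusions fail in positive characteristic (Example~\ref{ExCharp}).

\section{Notation and reminders}\label{Sec:Not}
In the whole text, $\k$ is a field, $n\ge 2$ and $x=(x_1,\ldots,x_n)$. For an integral domain $R$, we identify $\End_R(\A^n)$ with $R[x]^n$, and write composition as $f\circ g$ or $fg$. The invertible elements of Jacobian $1$ form the group $\SAut_R(\A^n)$. The translation by $v\in R^n$ is denoted by $\tau_v$. An automorphism is \emph{elementary in the direction $x_l$} if it adds to $x_l$ a polynomial in the other variables and leaves these unchanged. The elementary automorphisms generate a group $\E_n(R)$, and together with the affine ones they generate the group $\Tame_R(\A^n)$. If $R$ is a field, $\E_n(R)$ contains $\SL_n(R)$ and is normalised by the diagonal matrices, so that
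\[\E_n(R)=\Tame_R(\A^n)\cap \SAut_R(\A^n).\]
For integral domains $A\subseteq B$, one has by \cite[Lemma 4.1]{Blanc24}
\begin{equation}\label{AB}
\End_A(\A^n)\cap \SAut_B(\A^n)=\SAut_A(\A^n).
\end{equation}

When $\k$ is infinite, a subset of $\End_\k(\A^n)^m$ is \emph{closed} if, for each $d$, its elements of degree at most $d$ form a Zariski closed subset of the finite-dimensional space of all tuples of degree at most $d$. Subsets such as $G^m$ get the induced topology. Composition and inversion in $\SAut_\k(\A^n)$ are morphisms of ind-varieties (see \cite{FurterKraft}), so words with constants define continuous maps. An element of $\SAut_{\k[t]}(\A^n)^m$ defines a continuous map $\k\to \SAut_\k(\A^n)^m$, so its value at $0$ is in the closure of the set of its values on $\k^*$.

We write $\cO=\k[[t]]$ and $K=\k((t))$, with a $t$-adic absolute value $\lvert\cdot\rvert$. For a polynomial $P$ over $K$, or a tuple of polynomials, $\lVert P\rVert$ is the largest absolute value of a coefficient. This norm is ultrametric and multiplicative on $K[x]$, so $\varphi\mapsto P\circ\varphi$ is continuous on $K[x]^n$ for each fixed $P$. All limits over $K$ refer to this norm. By \eqref{AB}, the set
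\[U=\{f\in \SAut_K(\A^n)\mid \lVert f-\id\rVert<1\}\]
is the kernel of the reduction $\SAut_\cO(\A^n)\to\SAut_\k(\A^n)$. For $\varphi,\psi\in\SAut_K(\A^n)$, we write
\[\varphi\sim\psi\quad\text{if}\quad \varphi^{-1}\psi\in U.\]
This equivalence relation is preserved by left multiplication by $\SAut_K(\A^n)$ and by right multiplication by $\SAut_\k(\A^n)$. If $\varphi_N\to\varphi$ in $\SAut_K(\A^n)$, then $\varphi^{-1}\varphi_N\to\id$, so $\varphi_N\sim\varphi$ for large $N$.

We fix real numbers $\omega_1>\cdots>\omega_n>0$, linearly independent over $\mathbb{Q}$. The \emph{leading term} $\lt(P)$ of a non-zero $P\in K[x]$ is its term $\kappa x^\alpha$ with $\omega\cdot\alpha$ maximal, and we put $\alpha(P)=\alpha$ and $\deg_\omega(P)=\omega\cdot\alpha$. These notions extend to non-zero rational functions by $\lt(P/Q)=\lt(P)/\lt(Q)$, and $-\deg_\omega$ is a valuation.

A vector $a\in\Z_{>0}^n$ is \emph{adapted} to $P$ if $\lt(P)$ is the only term of $P$ whose exponent has maximal scalar product with $a$. Given finitely many $\beta\in\Z^n$, there is $a\in\Z_{>0}^n$ such that each $a\cdot\beta$ has the sign of $\omega\cdot\beta$. In particular, $a$ can be chosen adapted to finitely many given polynomials. Once $a$ is chosen, we write
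\[\rho_N=(x_1+t^{-Na_1},\ldots,x_n+t^{-Na_n}),\qquad N\ge 1.\]

\begin{lemma}\label{LemFar}
If $a$ is adapted to $P\in K[x]$ and $\lt(P)=\kappa x^\alpha$, then, for each $\varphi\in K[x]^n$, the polynomial $t^{Na\cdot\alpha}\,P\circ\rho_N\circ\varphi$ tends to $\kappa$ as $N\to\infty$.
\end{lemma}
\begin{proof}
A term $\kappa_\beta x^\beta$ of $P$ contributes $\kappa_\beta t^{Na\cdot(\alpha-\beta)}\prod_i(1+t^{Na_i}\varphi_i)^{\beta_i}$. This tends to $\kappa$ if $\beta=\alpha$, and to $0$ otherwise.
\end{proof}

\section{Automorphisms are tame near infinity}\label{Sec:Infinity}
\subsection{Changing the generators of the function field}
A \emph{generating tuple} is a tuple $z=(z_1,\ldots,z_n)$ of rational functions such that $\k(z)=\k(x)$. We consider two \emph{moves}, that turn a generating tuple into another one:
\begin{enumerate}
\item[(M)] replace $z$ with $(\prod_j z_j^{A_{ij}})_{i=1}^n$, where $A\in\GL_n(\Z)$;
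\item[(T)] if $\lt(z_i)$ is a constant $\kappa\in\k^*$, replace $z_i$ with $z_i-\kappa$.
\end{enumerate}
In the second case, the new entry satisfies $\deg_\omega(z_i-\kappa)<0$.

\begin{lemma}\label{LemPerron}
Finitely many moves transform any generating tuple into a tuple $z$ with $\lt(z_i)\in \k^*x_i$ for each $i$.
\end{lemma}
\begin{proof}
Let $L\subseteq\Z^n$ be the group generated by $\alpha(z_1),\ldots,\alpha(z_n)$. A move replaces $L$ with a group that contains it. As $\Z^n$ is noetherian, we may assume that no sequence of moves changes $L$. It is enough to prove that $L=\Z^n$, since a move (M) then concludes. After a move (M), we may assume that $\alpha(z_1),\ldots,\alpha(z_r)$ is a basis of $L$ and that $\alpha(z_l)=0$ for $l>r$. Put $B=\k[z_1^{\pm1},\ldots,z_r^{\pm1}]$. Distinct monomials in $z_1,\ldots,z_r$ have distinct values of $\alpha$, so $\alpha(B\setminus\{0\})=L$.

We claim that each $z_l$ with $l>r$ is a limit of elements of $B$ for the valuation $-\deg_\omega$. Put $\zeta_0=z_l$ and $\zeta_{j+1}=\zeta_j-\mu_j$, where $\mu_j=\kappa z_1^{b_1}\cdots z_r^{b_r}\in B$ is chosen with $\lt(\mu_j)=\lt(\zeta_j)$. Replacing the $l$-th entry $\zeta_j$ with $\zeta_{j+1}$ is a sequence of three moves: divide by $z_1^{b_1}\cdots z_r^{b_r}$, subtract $\kappa$, and multiply back. Hence $\zeta_{j+1}\ne0$ and $\alpha(\zeta_{j+1})\in L$, so the process never stops. The sequence $\deg_\omega(\zeta_j)$ is strictly decreasing, and we need to see that it tends to $-\infty$.

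For $i=1,\ldots,n$, write $z_i=\lt(z_i)\frac{1+p_i}{1+q_i}$, where $p_i,q_i$ are Laurent polynomials in $x$ all of whose monomials have negative $\deg_\omega$. Let $\Sigma\subseteq\Z^n$ be the monoid generated by the exponents of these finitely many monomials. Only finitely many elements of $\omega\cdot\Sigma$ lie above any given real number. Consider the ring
\[R=\{p/q\mid p,q\in\k[x^\beta: \beta\in \Sigma],\ q\text{ has a non-zero constant term}\}.\]
We have $\alpha(R\setminus\{0\})\subseteq\Sigma$, and each $z_i/\lt(z_i)$ is a unit of $R$. In particular $\zeta_0\in R$. If $\zeta_j\in R$, then $\lt(\zeta_j)\in R$, so $\mu_j\in\lt(\zeta_j)R^*\subseteq R$ and $\zeta_{j+1}\in R$. All the $\deg_\omega(\zeta_j)$ therefore lie in $\omega\cdot\Sigma$, which proves the claim.

By the claim, each non-zero $P\in\k[z_1,\ldots,z_n]$ is a limit of elements of $B$. It thus has the same leading term as some element of $B$, which gives $\alpha(P)\in L$. Since each $x_i$ is a quotient of two such elements, we get $L=\Z^n$.
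\end{proof}

\subsection{Maps close to the identity}
Let $\cA=\k[x][[t]]$ be the $t$-adic completion of $\cO[x]$. The set $\cA^n$ is a monoid under composition, and $\cU=\id+t\cA^n$ is a submonoid. A \emph{contraction} is a map $(\delta_1x_1,\ldots,\delta_nx_n)$ with all $\delta_i\in\cO\setminus\{0\}$. We denote by $\cM\subseteq\cA^n$ the monoid generated by $\cU$, $\GL_n(\k)$ and the contractions.

\begin{lemma}\label{LemMonoid}
Every element of $\cM$ is of the form $u e$, with $u\in\Tame_K(\A^n)$ and $e\in\cU$.
\end{lemma}
\begin{proof}
We show that the set of such products is stable under right multiplication by the generators of $\cM$. This is clear for $\cU$, and also for $\GL_n(\k)$, which normalises $\cU$. It remains to write $e\delta$ in the required form, where $e\in\cU$ and $\delta$ is a contraction.

We prove by induction on $M\ge1$ that there is $u\in\E_n(\cO)\cap\cU$ such that
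\[(ue)_i\in x_i+tx_i\cA+t^M\cA\quad\text{for }i=1,\ldots,n.\]
For $M=1$, take $u=\id$. Suppose that $u$ works for $M$. Separating the monomials divisible by $x_i$ from the others, we find $s_i\in\k[x]$, not involving $x_i$, with
\[(ue)_i\in x_i+t^Ms_i+tx_i\cA+t^{M+1}\cA.\]
Let $u'$ be the product of the $n$ elementary automorphisms $x_i\mapsto x_i-t^Ms_i$. Modulo $t^{M+1}$ we have $u'_i\equiv x_i-t^Ms_i$, and then $(u'ue)_i\equiv(ue)_i-t^Ms_i$ because $ue\in\cU$. So $u'u$ works for $M+1$.

Choose $M$ such that $t^M\in t\delta_i\cO$ for each $i$. Then $e'=\delta^{-1}ue\delta$ belongs to $\cU$, and $e\delta=(u^{-1}\delta)e'$.
\end{proof}

\subsection{Approximation on a distant polydisc}
Proposition~\ref{PropInfinity} is the case $N=1$ of the next statement.

\begin{proposition}\label{PropKey}
Let $g=(g_1,\ldots,g_n)\in\SAut_\k(\A^n)$. There is $a\in\Z_{>0}^n$, adapted to $g_1$, such that for each $N\ge1$ one can write
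\[g\rho_N=u_Ne_N,\qquad u_N\in\E_n(K),\quad e_N\in U,\]
where $\lVert e_N-\id\rVert\le\lvert t\rvert^N$ and the degree of $e_N$ does not depend on $N$.
\end{proposition}
\begin{proof}
Lemma~\ref{LemPerron} gives generating tuples $g=z^{(0)},z^{(1)},\ldots,z^{(s)}$, each obtained from the previous one by a move, with $\lt(z^{(s)}_i)\in\k^*x_i$. Write each entry $\zeta$ of these tuples as a quotient of polynomials. We choose $a$ adapted to $g_1$ and to all these polynomials, and such that $a\cdot\alpha(\zeta)<0$ whenever $\deg_\omega(\zeta)<0$. Put
\[\sigma=(t^{-a_1}(1+tx_1),\ldots,t^{-a_n}(1+tx_n)).\]
If $a$ is adapted to $P\in\k[x]$ and $\lt(P)=\kappa x^\alpha$, expanding each term gives
\[P\circ\sigma\in \kappa t^{-a\cdot\alpha}(1+t\kappa'+t\,\alpha\cdot x+t^2\cA)\]
for some $\kappa'\in\k$, where $\alpha\cdot x=\sum\alpha_ix_i$. Factoring out $1+t\kappa'$ and taking quotients, we obtain for each entry $\zeta$
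\begin{equation}\label{Expand}
\zeta\circ\sigma\in c\,(1+t\,\alpha(\zeta)\cdot x+t^2\cA)\quad\text{for some } c\in t^{-a\cdot\alpha(\zeta)}\cO^*.
\end{equation}

Call a tuple $z$ \emph{good} if there are $c_1,\ldots,c_n\in K^*$ and $\varphi\in\cM$ such that $z_i\circ\sigma=c_i(1+t\varphi_i)$ for each $i$. By \eqref{Expand}, the tuple $z^{(s)}$ is good, with $\varphi\in\cU$. Suppose that $z'=z^{(j+1)}$ is good, with data $c'_i$ and $\varphi'$. We check that $z=z^{(j)}$ is good too.

If the move is (M), then $z_i=\prod_l(z'_l)^{A_{il}}$ for some $A\in\GL_n(\Z)$. Define $\mu\in\cA^n$ by $1+t\mu_i=\prod_l(1+tx_l)^{A_{il}}$. Modulo $t$, it is the linear map given by the image of $A$ in $\GL_n(\k)$, so $\mu\in\GL_n(\k)\,\cU\subseteq\cM$. We take $c_i=\prod_l (c'_l)^{A_{il}}$ and $\varphi=\mu\varphi'$.

If the move is (T), then $z_i=\kappa+z'_i$ for one index $i$, with $\kappa\in\k^*$ and $\deg_\omega(z'_i)<0$. By \eqref{Expand} we have $c'_i\in t\cO$, and
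\[z_i\circ\sigma=(\kappa+c'_i)\Bigl(1+t\,\frac{c'_i}{\kappa+c'_i}\,\varphi'_i\Bigr).\]
We can thus take for $\varphi$ the composition of a contraction with $\varphi'$.

Hence $g$ is good, which gives $g\sigma=\ell\varphi$, where $\ell$ is an affine automorphism over $K$ and $\varphi\in\cM$. We have $\rho_1=\sigma\delta$ for the contraction $\delta=(t^{a_1-1}x_1,\ldots,t^{a_n-1}x_n)$. Lemma~\ref{LemMonoid}, applied to $\varphi\delta$, yields $g\rho_1=ue$ with $u\in\Tame_K(\A^n)$ and $e\in\cU$. Now $e=u^{-1}g\rho_1$ is a polynomial automorphism over $K$, so its Jacobian is a constant $\eta\in1+t\cO$. With $\Delta=(\eta x_1,x_2,\ldots,x_n)$, we replace $(u,e)$ by $(u\Delta,\Delta^{-1}e)$ and get $e\in U$, $u\in\E_n(K)$. It remains to apply to the coefficients the embedding $K\to K$ given by $t\mapsto t^N$, which fixes $g$ and sends $\rho_1$ to $\rho_N$.
\end{proof}

\section{Gluing automorphisms}\label{Sec:Gluing}
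In this section and the next one, $G$ is a group satisfying \eqref{Between}, and
\[\Gamma=\langle G,\E_n(K)\rangle\subseteq\SAut_K(\A^n).\]
A \emph{configuration} is a non-empty finite family $\Phi=(\varphi_i)_{i\in I}$ of elements of $\Gamma$. Each member should be thought of as an embedding of the unit polydisc into $\A^n_K$. For $f\in\Gamma$ we put $f\Phi=(f\varphi_i)_{i\in I}$. Two configurations with the same index set are \emph{equivalent}, written $(\varphi_i)\approx(\psi_i)$, if there is one $f\in\Gamma$ such that $f\varphi_i\sim\psi_i$ for all $i$. The disjoint union of configurations $\Phi_1,\ldots,\Phi_s$ is denoted by $(\Phi_1,\ldots,\Phi_s)$.

\subsection{Separated configurations}
A polynomial $P\in K[x]$ \emph{separates} $\Phi_1,\ldots,\Phi_s$ if there are $b_1,\ldots,b_s\in K$, called centres, such that
\[\lVert P\circ\varphi-b_j\rVert<\lvert b_j-b_l\rvert\quad\text{for all } j\ne l\text{ and all members }\varphi\text{ of }\Phi_j.\]

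\begin{lemma}\label{LemShear}
Suppose that $x_i$ separates $\Phi_1,\ldots,\Phi_s$. If $e\in\E_n(K)$ is a product of elementary automorphisms in directions other than $x_i$, then
\[(\Phi_1,\Phi_2,\ldots,\Phi_s)\approx(e\Phi_1,\Phi_2,\ldots,\Phi_s).\]
\end{lemma}
\begin{proof}
For $q\in K[x_i]$ and a member $\varphi$, write $q\varphi=q\circ\varphi$. Number the configurations so that $\lvert b_2-b_1\rvert\le\cdots\le\lvert b_s-b_1\rvert$, and put $\ell_j=\frac{x_i-b_j}{b_1-b_j}$ for $j\ge2$. For $\varphi$ in $\Phi_1$, we have $\lVert\ell_j\varphi-1\rVert<1$ for all $j$. For $\varphi$ in $\Phi_j$ with $j\ge2$, we have $\lVert\ell_j\varphi\rVert<1$, and $\lVert\ell_{j'}\varphi\rVert\le1$ for $j'>j$. Choosing successively large exponents $m_2,\ldots,m_s$, we get a polynomial $q=\prod\ell_j^{m_j}$ with $\lVert q\varphi-1\rVert<1$ on $\Phi_1$ and $\lVert q\varphi\rVert<1$ on the other configurations. Then
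\[\chi_N=1-(1-q^N)^N\in K[x_i]\]
satisfies $\chi_N\varphi\to1$ on $\Phi_1$ and $\chi_N\varphi\to0$ on the other configurations.

The factors of $e$ do not change $x_i$, so they preserve the hypothesis. We may thus assume that $e$ is given by $x_l\mapsto x_l+p$, where $l\ne i$ and $p$ does not involve $x_l$. The automorphism $f_N$ given by $x_l\mapsto x_l+\chi_Np$ is elementary. We have $f_N\varphi\to e\varphi$ on $\Phi_1$ and $f_N\varphi\to\varphi$ on the other configurations, so $f_N$ gives the equivalence for large $N$.
\end{proof}

Let $\Phi,\Psi$ be configurations whose members have norm at most $R$. If $v\in K^n$ satisfies $\lvert v_i\rvert>R$, then $x_i$ separates $\Phi$ and $\tau_v\Psi$. By Lemma~\ref{LemShear}, the equivalence class of $(\Phi,\tau_v\Psi)$ is unchanged when the other coordinates of $v$ are modified arbitrarily. As $n\ge2$, any two vectors of norm greater than $R$ are joined by a chain of such modifications. So the class of $(\Phi,\tau_v\Psi)$ is the same for all $v$ of large norm, and we denote it by
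\[\Phi\oplus\Psi.\]
Applying $\tau_{-v}$, we see that $\Phi$ and $\Psi$ play symmetric roles.

\begin{lemma}\label{LemSum}
The following hold:
\begin{enumerate}
\item\label{Sum1} If $s\ge 2$ and $x_i$ separates $\Phi_1,\ldots,\Phi_s$, the class of $(\Phi_1,\ldots,\Phi_s)$ is $\Phi_1\oplus(\Phi_2,\ldots,\Phi_s)$.
\item\label{Sum2} The class $\Phi\oplus\Psi$ only depends on the classes of $\Phi$ and $\Psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{Sum1}: Apply Lemma~\ref{LemShear} to a large translation in a direction other than $x_i$.

\ref{Sum2}: Replacing a member $\varphi$ with $\varphi'\sim\varphi$ does not change $\Phi\oplus\Psi$. Let $\Gamma'$ be the set of $f\in\Gamma$ such that $\Phi\oplus f\Psi=\Phi\oplus\Psi$ for all $\Phi,\Psi$, or equivalently such that $f\Phi\oplus\Psi=\Phi\oplus\Psi$ for all $\Phi,\Psi$. This is a subgroup, and we have to show that $\Gamma'=\Gamma$.

Let $e$ be elementary in the direction $x_l$. Take $i\ne l$ and $v$ with $\lvert v_i\rvert$ large. As $\tau_ve\tau_v^{-1}$ is elementary in the direction $x_l$, Lemma~\ref{LemShear} gives $(\Phi,\tau_v\Psi)\approx(\Phi,\tau_ve\Psi)$. Hence $\E_n(K)\subseteq\Gamma'$.

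Let now $g\in G$, and write $g\rho_N=u_Ne_N$ as in Proposition~\ref{PropKey}. Let $\lt(g_1)=\kappa x^\alpha$, so that $a\cdot\alpha>0$. For large $N$, three things hold. First, $\Phi\oplus\Psi$ is the class of $(\Phi,\rho_N\Psi)$, hence of $(g\Phi,g\rho_N\Psi)$. Secondly, $x_1$ separates $g\Phi$ and $g\rho_N\Psi$, with centres $0$ and $\kappa t^{-Na\cdot\alpha}$ (Lemma~\ref{LemFar}). Thirdly, $e_N\psi\sim\psi$ for each member $\psi$ of $\Psi$, because $e_N\to\id$ in bounded degree, which gives $e_N\psi\to\psi$. Using~\ref{Sum1} and $u_N\in\Gamma'$, we find
\[\Phi\oplus\Psi=g\Phi\oplus g\rho_N\Psi=g\Phi\oplus u_N\Psi=g\Phi\oplus\Psi.\]
So $G\subseteq\Gamma'$, and $\Gamma'=\Gamma$.
\end{proof}

A \emph{$\Gamma$-coordinate} is a polynomial $x_i\circ h$ with $h\in\Gamma$.

\begin{proposition}\label{PropGlue}
Suppose that a $\Gamma$-coordinate separates $\Phi_1,\ldots,\Phi_s$, that a $\Gamma$-coordinate separates $\Psi_1,\ldots,\Psi_s$, and that $\Phi_j\approx\Psi_j$ for each $j$. Then $(\Phi_1,\ldots,\Phi_s)\approx(\Psi_1,\ldots,\Psi_s)$.
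\end{proposition}
\begin{proof}
If $x_i\circ h$ separates the $\Phi_j$, then $x_i$ separates the $h\Phi_j$. We may thus assume that both $\Gamma$-coordinates are among $x_1,\ldots,x_n$. The result then follows from Lemma~\ref{LemSum}, by induction on $s$.
\end{proof}

\subsection{Split configurations}
A configuration is \emph{split} if it is equivalent to one whose members, viewed as configurations with one element, are separated by $x_1$. Configurations with one member are split, and so are non-empty subfamilies of split configurations.

\begin{lemma}\label{LemSplit}
The following hold:
\begin{enumerate}
\item\label{Split1} Two split configurations with the same index set are equivalent.
\item\label{Split2} If $\Phi_1,\ldots,\Phi_s$ are split and separated by a $\Gamma$-coordinate, then $(\Phi_1,\ldots,\Phi_s)$ is split.
\item\label{Split3} If $(\varphi_i)_{i\in I}$ is split and $\gamma_i\in G$ for each $i$, then $(\varphi_i\gamma_i)_{i\in I}$ is split.
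\end{enumerate}
\end{lemma}
\begin{proof}
\ref{Split1}: Any two configurations with one member are equivalent, so Proposition~\ref{PropGlue} applies.

\ref{Split2}: Let $m_j$ be the number of members of $\Phi_j$, and let $M>\max m_j$. Let $\Psi_j$ consist of the translations $(x_1+t^{-i}+t^{-jM},x_2,\ldots,x_n)$, for $1\le i\le m_j$. Then $x_1$ separates $\Psi_1,\ldots,\Psi_s$, and also separates all their individual members. By~\ref{Split1} we have $\Phi_j\approx\Psi_j$, and we conclude with Proposition~\ref{PropGlue}.

\ref{Split3}: Composing on the right with $\gamma_i$ preserves the relation $\sim$ and the norm of polynomials, so it preserves separation, with the same centres.
\end{proof}

The next result provides a polydisc whose images by finitely many given elements of $G$ can be moved independently of each other and of the unit polydisc.

\begin{proposition}\label{PropDisplace}
For each finite subset $S\subseteq G$, there is $\varphi\in\E_n(K)$ such that the configuration $(\id,(c\varphi)_{c\in S})$ is split.
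\end{proposition}
\begin{proof}
Let $S'=\{c^{-1}c'\mid c,c'\in S,\ c\ne c'\}$. As $K$ is infinite and no $h\in S'$ is the identity, we can choose one after the other points $p_h,q_h\in K^n$, for $h\in S'$, such that all the points $p_h,q_h,h(p_h),h(q_h)$ are distinct. Take $(A_1,\ldots,A_n)\in\SL_n(K)$ such that the linear form $A_1$ is injective on these points. By interpolation, there is a polynomial $\chi$ in one variable such that $P=A_n+\chi(A_1)$ has value $1$ at the points $h(p_h)$ and $0$ at the other ones. Then $P\circ h-P$ is not constant, for each $h\in S'$. Let $u\in\E_n(K)$ be the inverse of $(A_1,\ldots,A_{n-1},P)$.

For $c,c'\in S$, consider the $\Gamma$-coordinate $P_c=P\circ c^{-1}$ and the non-constant polynomial $Q_{c,c'}=P_c\circ c'u$. We have $Q_{c,c}=x_n$. If $c'\ne c$, then $Q_{c,c'}-x_n=(P\circ c^{-1}c'-P)\circ u$ is not constant. Since $\omega_n$ is the smallest of the $\omega_i$, this gives $\lt(Q_{c,c'})\ne x_n$.

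Choose $a$ adapted to all $Q_{c,c'}$, and such that distinct exponents $\alpha(Q_{c,c'})$ have distinct scalar products with $a$. We take $\varphi=u\rho_N$ with $N$ large. For a fixed $c\in S$, cut the configuration $(\id,(c'\varphi)_{c'\in S})$ into blocks: $\id$ is alone in its block, and the $c'\varphi$ are grouped according to $\lt(Q_{c,c'})$. In particular, $c\varphi$ is alone in its block.

For large $N$, the polynomial $P_c$ separates these blocks. Indeed, take the centre $0$ for $\id$, and the centre $b=\kappa t^{-Na\cdot\alpha}$ for the block with leading term $\kappa x^\alpha$. As $N\to\infty$, we have $\lvert b\rvert\to\infty$ and, by Lemma~\ref{LemFar}, $\lVert P_c\circ c'\varphi-b\rVert/\lvert b\rvert\to0$ on this block. Moreover, there is $\epsilon>0$, independent of $N$, such that the centres of two different blocks satisfy $\lvert b-b'\rvert\ge\epsilon\max(\lvert b\rvert,\lvert b'\rvert)$ for large $N$. We fix an $N$ that works for all $c\in S$.

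We now prove, by induction on the number of members, that each non-empty subfamily of $(\id,(c\varphi)_{c\in S})$ is split. A subfamily with at least two members contains some $c\varphi$. The blocks associated with $c$ cut it into at least two smaller configurations, which are split by induction and separated by $P_c$. It is then split by Lemma~\ref{LemSplit}\ref{Split2}.
\end{proof}

\section{Words with constants}\label{Sec:Words}
\subsection{Independent words}
The \emph{letters} of $G*F_r$ are the non-trivial constants and the \emph{variable letters} $y_l^{\pm1}$. Every element has a unique reduced expression as a product of letters, with no two adjacent constants and no variable letter adjacent to its inverse. Its \emph{length} is the number of variable letters in this expression. The powers of a conjugate of a constant have bounded length.

\begin{lemma}\label{LemOneWord}
Let $w\in G*F_r$.
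\begin{enumerate}
\item\label{One1} If $w$ is not conjugate to a constant, then for each $k\ge1$ the element $w^k$ has length at least $k$, and has the same first and last letters as $w$.
\item\label{One2} If moreover these two letters are variable letters, then $w$ is independent.
\item\label{One3} In general, $w$ is independent if and only if it is not of the form $\lambda c\lambda^{-1}d$, with $\lambda\in G*F_r$ and $c,d\in G$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{One1}: Write the reduced expression of $w$ as a juxtaposition $\lambda v\lambda^{-1}$, where $\lambda$ has as many letters as possible. Then $v$ contains a variable letter, and its first and last letters are not inverse to each other. So the reduced expression of $\lambda v^k\lambda^{-1}$ is obtained by juxtaposition, at worst merging two constants into a non-trivial one between consecutive copies of $v$.

\ref{One2}: Let $z$ be the generator of $F_1$. If $W\in G*F_1$ is not conjugate to a constant, it is conjugate to $z^{k_1}$ or to $z^{k_1}c_1\cdots z^{k_s}c_s$, with $s\ge 1$, all $k_i\ne0$ and all $c_i\in G\setminus\{\id\}$. By~\ref{One1}, each $w^{k_i}$ begins and ends with a variable letter, and in both cases the powers of $W(w)$ have unbounded length.

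\ref{One3}: If $w=\lambda c\lambda^{-1}d$, then $W=zd^{-1}$ shows that $w$ is not independent. Otherwise, write $w=c_0w'c_1$, where $c_0,c_1\in G$ and $w'$ begins and ends with a variable letter. As $w=(c_0w'c_0^{-1})c_0c_1$, the word $w'$ is not conjugate to a constant, so it is independent by~\ref{One2}. The same holds for $w$, since $z\mapsto c_0zc_1$ defines an automorphism of $G*F_1$ that is the identity on $G$.
\end{proof}

\begin{example}\label{ExMany}
Let $c_1,\ldots,c_m\in G\setminus\{\id\}$ be distinct and put $w_j=yc_jyc_jy\in G*F_1$. When these words are substituted into a reduced expression $W\in G*F_m$, the middle letter of a factor $w_j^{\pm1}$ is never cancelled. So the substitution does not decrease the length, and $w_1,\ldots,w_m$ are independent by Lemma~\ref{LemOneWord}\ref{One1}. For infinite $\k$, Theorem~\ref{ThmWords} says that they define a map $G\to G^m$ with dense image.
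\end{example}

\subsection{Solving independent systems in the limit}
\begin{proposition}\label{PropSolve}
Let $\k$ be any field, let $w_1,\ldots,w_m\in G*F_r$ be independent and let $g_1,\ldots,g_m\in G$. There are $G$-families $Y_1,\ldots,Y_r$ such that each $w_j(Y_1,\ldots,Y_r)$ belongs to $\SAut_{\k[t]}(\A^n)$ and has value $g_j$ at $t=0$.
\end{proposition}
\begin{proof}
Put $\Lambda=G*F_r$ and $H=\langle G,w_1,\ldots,w_m\rangle\subseteq\Lambda$. The substitution $G*F_m\to H$ is injective: an element of its kernel is conjugate to a constant by independence, and this constant has to be trivial. There is thus a homomorphism $\pi\colon H\to G$ that is the identity on $G$ and sends each $w_j$ to $g_j$.

For $\lambda\in\Lambda\setminus H$, we have $\lambda^{-1}G\lambda\cap H=\{1\}$. Indeed, suppose that $\lambda^{-1}c\lambda\in H$ with $c\in G\setminus\{\id\}$. By independence, $\lambda^{-1}c\lambda=h^{-1}c'h$ for some $h\in H$ and $c'\in G$. In the free product $\Lambda$, an element that conjugates a non-trivial constant to a constant lies in $G$. So $\lambda h^{-1}\in G$, against $\lambda\notin H$. Consequently, each element of the double coset $G\lambda H$ is written in a unique way as $c\lambda h$, with $c\in G$ and $h\in H$.

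Let $L\subseteq\Lambda$ be the finite set of all terminal segments of the reduced expressions of $w_1,\ldots,w_m$, including $1$ and the $w_j$ themselves. Let $G\lambda_1H,\ldots,G\lambda_sH$ be the double cosets other than $H$ that meet $L$, and choose a finite set $S\subseteq G$ with $L\subseteq H\cup\bigcup_i S\lambda_iH$. The group $G$ is infinite, so there are $d_1,\ldots,d_s\in G$ such that the sets $Sd_i$ are pairwise disjoint. Let $\varphi$ be given by Proposition~\ref{PropDisplace} for their union. We define a map $\Theta\colon H\cup\bigcup_iG\lambda_iH\to\Gamma$ by
\[\Theta(h)=\pi(h),\qquad\Theta(c\lambda_ih)=c\,d_i\,\varphi\,\pi(h)\qquad(c\in G,\ h\in H).\]
For each $\lambda$ in its domain, it satisfies
\begin{equation}\label{Equiv}
\Theta(c\lambda h)=c\,\Theta(\lambda)\,\pi(h)\qquad(c\in G,\ h\in H).
\end{equation}
By the choice of $\varphi$ and Lemma~\ref{LemSplit}\ref{Split3}, the map $\Theta$ sends any non-empty family of elements of $L$ lying in pairwise distinct cosets $\lambda H$ to a split configuration.

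Fix $l\in\{1,\ldots,r\}$ and put $L_l=\{\lambda\in L\mid y_l\lambda\in L\}$. We claim that there is $Y_l\in\Gamma$ with
\begin{equation}\label{Edge}
Y_l\,\Theta(\lambda)\sim\Theta(y_l\lambda)\quad\text{for all }\lambda\in L_l.
\end{equation}
We may assume $L_l\neq\emptyset$. Choose $L'\subseteq L_l$ with exactly one element in each coset $\lambda H$ that meets $L_l$. The configurations $(\Theta(\lambda))_{\lambda\in L'}$ and $(\Theta(y_l\lambda))_{\lambda\in L'}$ are both split, hence equivalent (Lemma~\ref{LemSplit}\ref{Split1}). This gives $Y_l$ satisfying \eqref{Edge} on $L'$. Multiplying on the right by elements $\pi(h)\in G$ and using \eqref{Equiv}, we get \eqref{Edge} on $L_l$.

Write $Y=(Y_1,\ldots,Y_r)$. We have $\lambda(Y)\sim\Theta(\lambda)$ for all $\lambda\in L$. This is clear for $\lambda=1$, and it is preserved when a letter is added on the left: use \eqref{Equiv} for a constant, \eqref{Edge} at $\lambda$ for the letter $y_l$, and \eqref{Edge} at $y_l^{-1}\lambda$ for the letter $y_l^{-1}$. In particular $w_j(Y)\sim\Theta(w_j)=g_j$, so that
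\begin{equation}\label{Close}
\lVert w_j(Y)-g_j\rVert<1\quad\text{for }j=1,\ldots,m.
\end{equation}

Each $Y_l$ is a product of elements of $G$ and of elementary automorphisms over $K$. The coefficients of the $w_j(Y)$ are polynomial functions of the finitely many non-zero coefficients of the polynomials added by these elementary automorphisms. As $\k[t,\frac1t]$ is dense in $K$, we can move the latter coefficients into $\k[t,\frac1t]$ and keep \eqref{Close}. The $Y_l$ are then $G$-families, and $w_j(Y)$ has coefficients in $\k[t,\frac1t]\cap\cO=\k[t]$ and value $g_j$ at $t=0$. It belongs to $\SAut_{\k[t]}(\A^n)$ by \eqref{AB}.
\end{proof}

\subsection{An obstruction given by fixed points}
For $f\in\End_\k(\A^n)$, let $\nu(f)$ be the number of points $p$, over an algebraic closure of $\k$, such that $f(p)=p$ and $\det((Df)_p-I)\ne0$. These points are isolated among the fixed points, so $\nu(f)$ is finite. It is invariant under conjugation.

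\begin{lemma}\label{LemFix}
Let $\k$ be infinite and let $M\ge1$. Then $\{f\in G\mid\nu(f)<M\}$ is a closed subset of $G$, different from $G$. In particular, no conjugacy class of $G$ is dense.
\end{lemma}
\begin{proof}
Let $V_d$ be the affine space of endomorphisms of degree at most $d$. Consider the subscheme of $V_d\times(\A^n)^M$ given by the $nM$ equations $f(p_i)=p_i$, inside the open set where the $p_i$ are distinct and all $\det((Df)_{p_i}-I)$ are non-zero. By the Jacobian criterion it is \'etale over $V_d$, so its image is open. The $\k$-points of this image are the $f$ with $\nu(f)\ge M$, which proves that our set is closed.

Let $q$ be a polynomial in one variable of degree $M$ with $M$ distinct roots in $\k$, and let $\epsilon=(-1)^{n-1}$. The automorphism
\[f=(x_2,\ldots,x_n,\ \epsilon x_1+(1-\epsilon)x_2+q(x_2))\]
lies in $\E_n(\k)\subseteq G$. Its fixed scheme is given by $x_1=\cdots=x_n$ and $q(x_1)=0$, so it consists of $M$ reduced points and $\nu(f)=M$.
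\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmWords}]
The implication $\ref{W1}\Rightarrow\ref{W2}$, over any field, is Proposition~\ref{PropSolve}. The implication $\ref{W2}\Rightarrow\ref{W3}$ holds because the values of $(w_j(Y))_{j}$ on $\k^*$ belong to the image of $G^r$. The last sentence of the theorem is Lemma~\ref{LemOneWord}\ref{One3}.

$\ref{W3}\Rightarrow\ref{W1}$: Suppose that $W\in G*F_m$ is not conjugate to a constant, but that $W(w_1,\ldots,w_m)$ is conjugate to $c\in G$. The image of $G^r\to G^m$ is then contained in
\[Z=\{(g_1,\ldots,g_m)\in G^m\mid\nu(W(g_1,\ldots,g_m))\le\nu(c)\},\]
which is closed by Lemma~\ref{LemFix}. Add a new variable $z_0$. The word $z_0Wz_0^{-1}\in G*F_{m+1}$ is not conjugate to a constant, as one sees by sending $z_0$ to $1$. It is therefore independent (Lemma~\ref{LemOneWord}\ref{One2}), and has a dense image by the implications already proven. By Lemma~\ref{LemFix}, it takes a value $f$ with $\nu(f)>\nu(c)$. As $\nu$ is invariant under conjugation, so does $W$. Hence $Z\ne G^m$, and~\ref{W3} fails.
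\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmTwo}]
The $k$-th power of $w=y_1f_1y_1^{-1}y_2f_2y_2^{-1}$ has length $4k$, so $w$ is not conjugate to a constant, and is independent by Lemma~\ref{LemOneWord}\ref{One2}. Proposition~\ref{PropSolve} gives~\ref{Two1}, and thus the density in~\ref{Two2}. A single class is not dense by Lemma~\ref{LemFix}. Finally, a non-trivial normal subgroup of $G$ contains the square of a non-trivial conjugacy class, so it is equal to $G$ if it is closed in $G$.
\end{proof}

\section{Closed subgroups normalised by the special affine group}
The following proposition is the counterpart in $\SAut_\k(\A^n)$ of \cite[Theorem 1.2]{Edo}. The proof is again a degeneration by a diagonal one-parameter subgroup. Homotheties are not available here, and rescaling a vector field takes their place.

\begin{proposition}\label{PropSAff}
Let $\mathrm{char}(\k)=0$. Every closed subgroup $H\subseteq\SAut_\k(\A^n)$ with $\SAff_n(\k)\subsetneq H$ contains $\E_n(\k)$.
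\end{proposition}
\begin{proof}
Let $f\in H$ be of degree $d\ge2$. We first show that, for some $m\ge d$,
\begin{equation}\label{Root}
(x_1+sx_n^m,x_2,\ldots,x_n)\in H\quad\text{for all }s\in\k.
\end{equation}
Take $j$ with $\deg(f_j)=d$ and $i\ne j$, and let $e_s$ be the linear map $x_i\mapsto x_i+sx_j$. The elements $f^{-1}e_sf\in H$ form the flow $\exp(s\xi)$ of a locally nilpotent vector field $\xi$ of divergence zero. This field is the product of $f_j$ with the $i$-th column of $(Df)^{-1}$, so it has degree $m\ge d$. Let $\xi_m$ be its homogeneous part of degree $m$, which also has divergence zero.

If $\xi_m(p)$ were collinear with $p$ for all $p\in\k^n$, we would have $\xi_m=q\sum x_l\partial_l$, with $q\ne0$ homogeneous of degree $m-1$. This is impossible, as the divergence would be $(n+m-1)q\ne0$. After conjugating by an element of $\SL_n(\k)$, we may thus assume that the first coordinate $\kappa$ of $\xi_m(0,\ldots,0,1)$ is not zero. This $\kappa$ is the coefficient of $x_n^m\partial_1$ in $\xi$.

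Choose integers $a_1<\cdots<a_n$ of sum zero, and put $\delta=(t^{-a_1}x_1,\ldots,t^{-a_n}x_n)$. Then $\delta^{-1}\exp(s\xi)\delta=\exp(s\xi^\delta)$, where $\xi^\delta$ is obtained by multiplying each term $x^\alpha\partial_l$ of $\xi$ by $t^{a_l-a\cdot\alpha}$. Among the terms of degree at most $m$, this exponent is minimal only for $x_n^m\partial_1$. So the locally nilpotent field $\xi'=t^{ma_n-a_1}\xi^\delta$ has coefficients in $\k[t]$ and value $\kappa x_n^m\partial_1$ at $t=0$. For each $s\in\k$, the values of $\exp(s\xi')\in\SAut_{\k[t]}(\A^n)$ on $\k^*$ lie in $H$. As $H$ is closed, we obtain \eqref{Root}.

Conjugating by $\SL_n(\k)$, we also get $(x_1,\ldots,x_{n-1},x_n+x_1^m)\in H$, so $H$ contains an element of degree $m^2>d$. Repeating the argument, we see that \eqref{Root} holds for arbitrarily large $m$. Now
\[V=\{q\in\k[x_2,\ldots,x_n]\mid(x_1+sq,x_2,\ldots,x_n)\in H\text{ for all }s\in\k\}\]
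is a vector space. It is stable under affine changes of the variables $x_2,\ldots,x_n$, since these extend to elements of $\SAff_n(\k)$ by rescaling $x_1$. For arbitrarily large $m$, it therefore contains the $m$-th powers of all polynomials of degree $1$. In characteristic $0$ these span the polynomials of degree at most $m$, so $V=\k[x_2,\ldots,x_n]$. Conjugating once more by $\SL_n(\k)$, we find all elementary automorphisms in $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmSAff}]
Let $G$ be the normaliser of $H$ in $\SAut_\k(\A^n)$. It is closed, being the intersection of the preimages of $H$ under the continuous maps $g\mapsto ghg^{-1}$ and $g\mapsto g^{-1}hg$, for $h\in H$. It contains $\SAff_n(\k)$ and $H$, so it contains $\E_n(\k)$ by Proposition~\ref{PropSAff}. By Theorem~\ref{ThmTwo}, the group $G$ is topologically simple. As $H$ is a non-trivial closed normal subgroup of $G$, we get $H=G$.
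\end{proof}

\begin{example}\label{ExCharp}
Let $\k$ be infinite of characteristic $p>0$. The elements of $\SAut_\k(\A^n)$ whose derivative is a constant matrix form a closed subgroup $H$. It contains $\SAff_n(\k)$ and $(x_1+x_2^p,x_2,\ldots,x_n)$, but not $(x_1+x_2^{p+1},x_2,\ldots,x_n)$. The kernel of $D\colon H\to\SL_n(\k)$ is a closed normal subgroup, different from $\{\id\}$ and from $H$. So Theorem~\ref{ThmSAff} needs its assumption on the characteristic.
\end{example}

\end{document}
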